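\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Db}{\mathcal{D}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The TF Limit and Crystallization for Dilute Gases\\ in a Homogeneous Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the leading term of the ground state energy of a dilute three-dimensional gas in a fixed homogeneous magnetic field $B$, or equivalently of a gas whose rotation cancels a harmonic trap. The pair potential is repulsive and of finite range, and may have a hard core. For bosons and fermions alike, the energy per particle in the thermodynamic limit exceeds the Landau energy $B$ by
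\[
\Big(\frac{2\pi\rho}{B}\,\frac{|\ln\rho|}{\ln|\ln\rho|}\Big)^2(1+o(1))
\]
as the density $\rho$ tends to zero. The scattering length does not appear. In a trap, the energy and the density are given by a cubic `Thomas--Fermi' (TF) functional of the density alone. We also prove that the ground state crystallizes locally in this limit: the particles line up in columns along the field, and the columns form a triangular lattice.
\end{abstract}

\section{Introduction}

The ground state energy of a repulsive quantum gas at low density $\rho$ is well understood when there is no magnetic field. For bosons in three dimensions it is $4\pi a\rho$ per particle, where $a$ is the scattering length \cite{Dy,LY}, and the next order is known as well \cite{FS}. For fermions the interaction is a small correction to the Fermi energy \cite{LSS}. In one dimension the leading term is $\pi^2\rho^2/3$ for both statistics \cite{Gi,ARS}. We consider the same problem in a homogeneous field $B>0$, which may also be the Coriolis field of a rotating gas. The lowest Landau level is macroscopically degenerate, and at fixed $B$ the limit $\rho\to0$ is a strongly correlated regime.

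The rigorous results on rotating gases concern other regimes. Lieb and Seiringer \cite{LS} derived Gross--Pitaevskii theory with rotation. Bru, Correggi, Pickl and Yngvason \cite{BCPY} obtained a TF functional directly from the many-body Hamiltonian, in a range where the Landau energy is negligible against the leading term. For a gas confined to a layer, the mean-field regime of the lowest Landau level is treated in \cite{LSY} and, on the level of the effective functional, recently in \cite{DS}. Strongly correlated states were derived from the full Hamiltonian in \cite{LeS,SY}, again for a layer and at fixed particle number. For the extended three-dimensional gas at fixed $B$ we know of no result, or conjectured formula, that gives even the order of magnitude of the energy above the Landau level.

We determine this energy with its constant. The mechanism is the following. Two particles in the lowest Landau level with relative angular momentum $k$ feel the potential with a strength that is $1/k!$ up to exponential factors. These numbers are Haldane's pseudopotentials \cite{Ha}, and their decay is known from one-body spectral theory \cite{RW,MR}. For the slow motion along the field, a coupling much larger than $\rho$ is an impenetrable barrier and a much smaller one is invisible. There is therefore a sharp threshold at $k\approx|\ln\rho|/\ln|\ln\rho|$. Across the field the particles behave like classical discs whose diameter is set by this threshold, and overlapping discs cannot pass each other along the field. The best arrangement turns out to be a densest disc packing, with a one-dimensional Fermi gas above each disc.

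As in \cite{BCPY}, the phase of the wave function is complicated, but the leading energy can be found without knowing it. For the lower bound, the part of the kinetic energy that contains the vector potential is dropped, the energy is linearized by the TF chemical potential, and space is cut into boxes. For the upper bound, the vector potential is compensated locally by a phase built on a lattice, and a correlation factor repairs the short distances. The density follows by Griffiths' argument \cite{Gr}. The treatment of the trap follows \cite{BCPY}. There are two main ingredients. First, before it is dropped, the transverse kinetic energy is used to spread the repulsion over a large disc. This plays the role of Dyson's lemma \cite{Dy} and rests on a three circles inequality. Second, the problem left in a box is solved by combining Dilworth's theorem on partially ordered sets \cite{Di} with Thue's theorem on disc packings \cite{FT}.

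The case of near equality gives the crystalline structure. Few crystallization results exist for quantum systems in the continuum; see the review \cite{BL}. A lattice of rods was proposed for electrons in very strong fields in \cite{KG}, where it is due to the Coulomb force. In our setting the lattice spacing is much larger than the range of the force. The order we prove is local and holds in the limit $\rho\to0$. We do not prove long range order at fixed density, we give no rates, and we do not treat the crossover to the regime of \cite{BCPY}.

Section 2 states the results. Section 3 solves the disc model. Section 4 reduces the quantum mechanical (QM) problem to that model and constructs the trial state. An inequality for band-limited functions is proved in the Appendix.

\section{General Setting and Main Results}

We consider $N$ spinless bosons or fermions in $\R^3$, in units where $\hbar$ and twice the mass equal 1. Points are written $x=(w,z)$ with $w\in\mathbb C\simeq\R^2$, and $A(x)=\frac12B\,e_z\wedge x$. The pair potential $v:\R^3\to[0,\infty]$ is measurable and even, and for some $R_0,r_0,v_0>0$
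\begin{equation}
v(x)=0\quad\text{for }|x|>R_0,\qquad v(x)\ge v_0\quad\text{for }|x|\le 2r_0 .
\end{equation}
Both $v$ and $B$ are fixed. The size $L$ of the system and the density parameter $\rho$ are related by $N=\rho L^3$. We define
\begin{equation}\label{par}
m=\frac{|\ln\rho|}{\ln|\ln\rho|},\qquad D=2\sqrt{m/B},\qquad n=\tfrac{\sqrt3}{2}D^2\rho .
\end{equation}
The length $D$ will be the distance between neighboring columns, and $n$ the number of particles per unit length of a column at density $\rho$.

The Hamiltonian, with the Landau energy subtracted, is
\begin{equation}
H_N=\sum_{j=1}^N\Big\{(-i\nabla_j-A(x_j))^2-B+n^2V(x_j/L)\Big\}+\sum_{i<j}v(x_i-x_j).
\end{equation}
The trap $V$ is of one of two kinds. Either it is continuous, nonnegative and tends to $\infty$ at infinity, or it is \emph{flat}, which means $V=0$ in the unit cube and $V=\infty$ outside. Since $(-i\nabla-A)^2=-\Delta-BL_z+\frac14B^2|w|^2$, the same operator describes a gas rotating at the critical speed of a harmonic trap and held together by a weak additional potential. We write $E^\QM$ for the bottom of the spectrum of $H_N$ on symmetric or on antisymmetric functions.

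The \emph{TF functional} is
\begin{equation}
\mathcal E^\TF[\sigma]=\int_{\R^3}\Big(\frac{\pi^2}{3}\sigma^3+V\sigma\Big),\qquad \sigma\ge0,\quad\int\sigma=1 .
\end{equation}
Its minimizer and its minimum are
\begin{equation}\label{tf}
\sigma^\TF=\pi^{-1}[\mu^\TF-V]_+^{1/2},\qquad E^\TF=\mu^\TF-\frac2{3\pi}\int[\mu^\TF-V]_+^{3/2},
\end{equation}
with $\mu^\TF$ fixed by the normalization. For the flat trap $\mu^\TF=\pi^2$ and $E^\TF=\pi^2/3$.

All limits below are taken along sequences with
\begin{equation}\label{lim}
\rho\to0,\qquad nL\to\infty .
\end{equation}
The second condition says that a column contains many particles. There is no upper bound on $N$.

\begin{theorem}[QM energy asymptotics]\label{thE}
For both statistics, in the limit \eqref{lim},
\begin{equation}
\frac{E^\QM}{Nn^2}\to E^\TF .
\end{equation}
In particular, if $e(\rho)$ is any limit point of $E^\QM/N$ in the flat trap as $L\to\infty$ at fixed $\rho$, then
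\begin{equation}\label{main}
e(\rho)=\frac{4\pi^2}{B^2}\,\rho^2\Big(\frac{|\ln\rho|}{\ln|\ln\rho|}\Big)^2(1+o(1))\qquad\text{as }\rho\to0 .
\end{equation}
\end{theorem}

For bosons this is much smaller than the field-free value $4\pi a\rho$. For fermions it is much larger than the value $4\pi^4\rho^2/(3B^2)$ of the ideal gas in the field, however weak the repulsion may be.

Normalized functions $\Psi$ with $\langle\Psi,H_N\Psi\rangle/E^\QM\to1$ will be called \emph{approximate ground states}. We denote by $\sigma_\Psi$ the probability density of $x_1/L$ in the state $\Psi$.

\begin{theorem}[QM density asymptotics]\label{thD}
For approximate ground states, $\int f\sigma_\Psi\to\int f\sigma^\TF$ for every continuous $f$ of compact support.
\end{theorem}

To describe the microscopic structure, let $T,\delta>0$ and consider a configuration of points $(y_j,t_j)\in\R^2\times\R$. We say that the point $i$ is \emph{$(T,\delta)$-regular} if there is a triangular lattice $\Lambda\subset\R^2$ of spacing 1, in any position and orientation, such that
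\begin{equation}
\operatorname{dist}(y_j,\Lambda)\le\delta\quad\text{for all $j$ with }|y_j-y_i|\le T,\ |t_j-t_i|\le T .
\end{equation}

\begin{theorem}[Local crystallization]\label{thC}
Let the trap be flat and put $y_j=w_j/D$, $t_j=nz_j$. For every $T,\delta>0$, the expected number of particles that are not $(T,\delta)$-regular in an approximate ground state is $o(N)$.
\end{theorem}

In these coordinates the mean density is $2/\sqrt3$. The window in the definition of regularity thus contains at least of the order of $T^3$ particles on average.

From now on the unit of length is chosen so that $B=2$. Then $D^2=2m$ and $n=\sqrt3\,m\rho$. The only property of $m$ that we use is $m\ln m=(1+o(1))|\ln\rho|$, which is not affected by this choice. It implies
\begin{equation}\label{sizes}
m^{-m}=\rho^{1+o(1)},\qquad e^{O(m)}=\rho^{o(1)},\qquad n=\rho^{1+o(1)} .
\end{equation}
With $\Db=2\partial_{\bar w}+w$ we have $(-i\nabla-A)^2-2=\Db^*\Db-\partial_z^2$. The quadratic form of $H_N$ without the trap is therefore
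\begin{equation}\label{Q}
\Q[\Psi]=\int\Big\{\sum_j\big(|\Db_j\Psi|^2+|\partial_{z_j}\Psi|^2\big)+\sum_{i<j}v(x_i-x_j)|\Psi|^2\Big\},
\end{equation}
the integral of a nonnegative density. The letters $C,c$ denote positive constants that may change from line to line. We put $\tau=2/\sqrt3$.

\section{From Hard Discs to TF}

Let $K\ge3$ be an integer and fix points $y_1,\dots,y_M\in[1,K-1]^2$. We call $i\ne j$ \emph{neighbors} if $|y_i-y_j|<1$. A function $\varphi\in H^1([0,K]^M)$ of the variables $t_1,\dots,t_M$ is \emph{admissible} if it vanishes on the hyperplane $t_i=t_j$ whenever $i$ and $j$ are neighbors. No permutation symmetry is assumed.

We use Thue's theorem in its local form; see \cite{FT}.

\begin{lemma}[Disc packings]\label{thue}
Let $S\subset\R^2$ have mutual distances at least 1, and let $y\in S$. The part of the Voronoi cell of $y$ within distance $1/\sqrt3$ of $y$ has area at least $1/\tau$. Equality holds only if $S$ contains the vertices of a regular hexagon of radius 1 centered at $y$.
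\end{lemma}

In particular, a subset of $[1,K-1]^2$ with mutual distances at least 1 has at most $\tau K^2$ points.

\subsection{The energy}

Let $p^2$ be the Neumann Laplacian on $[0,K]$. For $\mu\ge0$ put
\begin{equation}\label{PK}
P_K(\mu)=\Tr[\mu-p^2]_+=\sum_{j\ge0}\big[\mu-(\pi j/K)^2\big]_+\le\frac{2}{3\pi}K\mu^{3/2}+\mu .
\end{equation}

\begin{proposition}[Energy of the disc model]\label{disc}
Every admissible $\varphi$ satisfies
\begin{equation}
\|\nabla\varphi\|^2\ge\big(\mu M-\tau K^2P_K(\mu)\big)\|\varphi\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
The hyperplanes belonging to neighbors cut $[0,K]^M$ into convex \emph{chambers}. The restriction of $\varphi$ to a chamber, extended by zero, is admissible, and both sides of the inequality are additive over chambers. We may thus assume that $\varphi$ is normalized and supported in one chamber.

In the chamber each pair of neighbors has a definite order $t_i<t_j$. These relations generate a partial order on $\{1,\dots,M\}$. Incomparable elements are not neighbors, so a set of pairwise incomparable elements has at most $\tau K^2$ members. Dilworth's theorem \cite{Di} states that a finite partially ordered set is a disjoint union of as many chains as there are elements in its largest such set. Adding empty chains, we obtain a partition into exactly $\lfloor\tau K^2\rfloor$ chains.

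Consider a chain $c$ with $k$ elements. Its variables are increasingly ordered throughout the chamber. The function $\tilde\varphi=(k!)^{-1/2}\sum_\pi(\operatorname{sgn}\pi)\,\varphi\circ\pi$, where $\pi$ permutes these variables, is a sum of terms with disjoint supports. It has the same norm and the same kinetic energy as $\varphi$, and it is antisymmetric in the variables of $c$. Its one-particle density matrix $\gamma_c$ for these variables satisfies $0\le\gamma_c\le1$ and $\Tr\gamma_c=k$. Hence
\begin{equation}\label{Dc}
\begin{split}
\Delta_c&:=\sum_{i\in c}\|\partial_i\varphi\|^2-\mu k+P_K(\mu)\\
&=\Tr[p^2-\mu]_+\gamma_c+\Tr[\mu-p^2]_+(1-\gamma_c)\ge0 .
\end{split}
\end{equation}
Summation over the chains gives the claim.
\end{proof}

\subsection{States of nearly minimal energy}

In this subsection $\mu=\pi^2$. The \emph{deficit} of an admissible function is
\[
\Delta[\varphi]=\|\nabla\varphi\|^2-\big(\pi^2M-\tau K^2P_K(\pi^2)\big)\|\varphi\|^2\ge0 .
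\]
Let $I(y,t)$ be the number of points of the configuration $(y_j,t_j)_{j\le M}$ that are not $(T,\delta)$-regular.

\begin{proposition}[Order in the disc model]\label{order}
Given $T,\delta,\eta>0$, there are $C_1\ge1$ and $K_1$ such that for all $K\ge K_1$, all $M$, all $y_1,\dots,y_M$ and all admissible $\varphi$,
\begin{equation}
\int I|\varphi|^2\le\eta K^3\|\varphi\|^2+C_1\Delta[\varphi].
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. By additivity there is then a sequence of normalized functions $\varphi$, each supported in one chamber, such that $K\to\infty$ and $\int I|\varphi|^2>\eta K^3+C_1\Delta[\varphi]$ with $C_1\to\infty$. Proposition \ref{disc} with $\mu=\pi^2+1$ gives $I\le M\le CK^3+\Delta[\varphi]$. It follows that
\begin{equation}\label{small}
\sum_c\Delta_c\le\Delta[\varphi]=o(K^3),\qquad M+\|\nabla\varphi\|^2\le CK^3 .
\end{equation}
Expectations below refer to the probability density $|\varphi|^2$. Let $g_i$ be the distance from $t_i$ down to the preceding particle of its chain, or to $0$ if $i$ is the first one. We shall show that the unit-diameter cylinders with axes $\{y_i\}\times(t_i-g_i,t_i)$ form, in the limit, a densest packing.

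\emph{Step 1: Local particle numbers.} Cut $[0,K]^3$ into cells of size $\frac12\times\frac12\times1$. All particles in a cell are neighbors. By antisymmetric extension as above, $k$ of them have Neumann energy at least $\sum_{j<k}(\pi j)^2\ge(k-1)_+^3$. Thus the occupation numbers $k_q$ of the cells $q$ satisfy
\begin{equation}\label{third}
\sum_q\langle k_q^3\rangle\le CK^3 .
\end{equation}

\emph{Step 2: Heights are rarely close.} Let $0<s<1$ and $R>0$. If $i$ is not the first in its chain, $\varphi$ vanishes when $t_i$ lies below the preceding particle. The probability that $g_i\le s$ is then at most $s^2\|\partial_i\varphi\|^2$. Hence
\begin{equation}\label{gap0}
\langle\#\{i:g_i\le s\}\rangle\le Cs^2K^3+\tau K^2 .
\end{equation}
We also claim that
\begin{equation}\label{ties}
\big\langle\#\{j:\ |y_i-y_j|\le R,\ |t_i-t_j|\le s\text{ for some }i\ne j\}\big\rangle\le C_R\sqrt s\,K^3 .
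\end{equation}
Fix $j$ and all variables except $t_j$. For an interval $J=[l,l+1]$, let $\nu_J$ count the $i\ne j$ with $|y_i-y_j|\le R$ and $\operatorname{dist}(t_i,J)\le1$. The values $t_j\in J$ counted in \eqref{ties} have measure at most $2s\nu_J$, and $\sup_J|\varphi|^2\le2\int_J(|\varphi|^2+|\partial_j\varphi|^2)$. The intervals with $\nu_J\le s^{-1/2}$ therefore contribute at most $4\sqrt s\,(1+\|\partial_j\varphi\|^2)$. The others contribute at most $\sqrt s$ times the expectation of $\nu_J$ for the interval containing $t_j$. Summing over $j$ and using \eqref{small} and \eqref{third} gives \eqref{ties}.

\emph{Step 3: Long gaps are rare.} Fix a length $\ell\ge1$ and consider the intervals $J=[l\ell,(l+1)\ell]\subset[0,K]$. Let $f_J$ be the normalized Dirichlet ground state of $J$, so that $\|f_J'\|^2=\pi^2/\ell^2$. The probability that the chain $c$ has no particle in $J$ is at most $\langle f_J,(1-\gamma_c)f_J\rangle$. With $F=\one(p^2\le\pi^2/2)$,
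\[
\langle f_J,(1-\gamma_c)f_J\rangle\le2\|(1-F)f_J\|^2+2\langle Ff_J,(1-\gamma_c)Ff_J\rangle .
\]
The $f_J$ are orthonormal, and $\Tr F(1-\gamma_c)\le C\Delta_c$ by \eqref{Dc}. The expected number of empty intervals is thus at most $CK\ell^{-3}+C\Delta_c$.

A gap of length $g>3\ell$ in the chain contains at least $g/(3\ell)$ empty intervals. The gap above the last particle is either of this kind or has length at most $3\ell$. Summing over the $\lfloor\tau K^2\rfloor$ chains we obtain
\begin{equation}\label{long}
\Big\langle\sum_ig_i\,\one(g_i\le3\ell)\Big\rangle\ge\big(\tau-C\ell^{-2}-o(1)\big)K^3 .
\end{equation}

\emph{Step 4: Overlaps are rare.} Fix $0<s\le\ell$. Call $i$ \emph{blocked} if it has a neighbor $j$ with
\[
t_i-g_i+s<t_j<t_i<t_j+\ell .
\]
Such a $j$ belongs to another chain. Consider the antisymmetric extension $\tilde\varphi$ for the chain $c$ of $i$, as a function $f$ of one of its $k$ variables with all others fixed. Suppose that this variable sits at a point where $f\neq0$ and the particle is blocked by $j$. Moving it into $(t_j-s,t_j)$ does not change its rank in the chain, but it reverses its order relative to $j$. So $f$ vanishes on that interval.

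By Lemma \ref{band} and \eqref{Dc}, for every $\epsilon>0$ the expected number of blocked particles in $c$ is at most
\[
\epsilon k+C_\epsilon\Tr\one(p^2>2\pi^2)\gamma_c\le\epsilon k+C_\epsilon\Delta_c .
\]
By \eqref{small} the expected total number of blocked particles is $o(K^3)$.

\emph{Step 5: The limiting process.} Choose a point uniformly in $[0,K]^3$, independently of $t$, and take it as origin. We get a random configuration of points $(y_i,t_i)$ with marks $g_i$ in the compact space $[0,\infty]$. By \eqref{third}, the number of points in any fixed bounded set has bounded third moments. Along a subsequence the configurations therefore converge in law, in the vague topology, to a stationary marked point process (see \cite{Ka}).

The probability of an open set of configurations cannot increase in the limit. Steps 2 and 4, for all rational values of the parameters, show that almost surely:
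\begin{itemize}
\item[(a)] all marks are positive and all heights $t_i$ are distinct;
\item[(b)] if $i\ne j$ and $|y_i-y_j|<1$, the intervals $(t_i-g_i,t_i)$ and $(t_j-g_j,t_j)$ are disjoint.
\end{itemize}
The function $g\one(g\le3\ell)$ is bounded and upper semicontinuous, and the local numbers are uniformly integrable. So \eqref{long}, with $\ell\to\infty$, shows that the expected sum of the marks in a unit cube is at least $\tau$.

For fixed $t$ let $S(t)=\{y_i:\ t_i-g_i<t<t_i\}$. This is a stationary subset of the plane with mutual distances at least 1 and intensity at least $\tau$. Consider the truncated Voronoi cells of Lemma \ref{thue}. The expected total area of the cells of the points in a unit square equals the probability that the origin is covered by a cell, and so it is at most 1. This forces equality in Lemma \ref{thue} at every point, and the origin is almost surely covered. Hence, almost surely, $S(t)$ is a triangular lattice of spacing 1 for every rational $t$.

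This lattice does not depend on $t$. Indeed, let $t_*\in\R$. By (a) there is an $\epsilon>0$ such that at most one point with $|y_i|\le3$ has its height within $\epsilon$ of $t_*$. If $t<t'$ are rationals within $\epsilon$ of $t_*$, all sites of $S(t)$ in the disc $|y|\le3$, except possibly one, also belong to $S(t')$. The two lattices share two adjacent sites and so coincide. Thus $S$ is constant near every $t_*$, and hence constant. Since all marks are positive, every $y_i$ lies on this lattice.

It follows that the probability of finding an irregular point in the unit cube around the random origin tends to zero. By uniform integrability the expected number of such points tends to zero as well. But this number is at least $\frac18K^{-3}\int I|\varphi|^2>\eta/8$, a contradiction.
\end{proof}

\section{Proofs of the QM Limit Theorems}

\subsection{Bounds on the QM energy}

We start with the inequality that turns the potential into a hard disc. Its variable $\zeta$ is the relative transverse coordinate of a pair.

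\begin{lemma}[Three circles]\label{three}
Let $0<\theta<1$ and $\theta'=(1+\theta)/2$. There is a $c>0$ such that for small $\rho$ and all $\psi\in H^1(\{|\zeta|<D\})$,
\begin{multline}
\int_{|\zeta|\le\theta D}|\psi|^2\le\rho^{-\theta'}\Big(\int_{|\zeta|\le r_0}|\psi|^2+\int_{|\zeta|\le D}|(4\partial_{\bar\zeta}+\zeta)\psi|^2\Big)\\+e^{-cm}\int_{|\zeta|\le D}|\psi|^2 .
\end{multline}
\end{lemma}

\begin{proof}
Write $\psi=fe^{-|\zeta|^2/4}$, so that $(4\partial_{\bar\zeta}+\zeta)\psi=4(\partial_{\bar\zeta}f)e^{-|\zeta|^2/4}$. Put $\|f\|_r^2=\int_{|\zeta|\le r}|f|^2e^{-|\zeta|^2/2}$.

For $k\le\theta m$ we have $\|\zeta^k\|^2_{\theta D}\le2\pi(2m)^k$ and $\|\zeta^k\|^2_{r_0}\ge C^{-m}$. By \eqref{sizes} the ratio of these numbers is at most $\rho^{-\theta+o(1)}$. For $k>\theta m$ a change of variables gives
\[
\frac{\|\zeta^k\|_D^2}{\|\zeta^k\|^2_{\theta D}}\ge\frac{\int_0^{\theta m}u^ke^{-u}du}{\int_0^{\theta^2m}u^ke^{-u}du}\ge\theta^{-k}e^{-(\theta-\theta^2)m}\ge e^{cm},
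\]
where $c=\theta(\theta-1-\ln\theta)>0$. The monomials are orthogonal on every disc centered at 0. A holomorphic function $g$ therefore satisfies
\begin{equation}\label{hol}
\|g\|^2_{\theta D}\le\rho^{-\theta+o(1)}\|g\|^2_{r_0}+e^{-cm}\|g\|_D^2 .
\end{equation}

In general, let $u$ be the convolution of $1/(\pi\zeta)$ with $\one_{|\zeta|\le D}\,\partial_{\bar\zeta}f$. Then $g=f-u$ is holomorphic in the disc. Young's inequality and $e^{-m}\le e^{-|\zeta|^2/2}\le1$ give
\[
\|u\|_D^2\le16D^2e^m\|\partial_{\bar\zeta}f\|_D^2=\rho^{o(1)}\|\partial_{\bar\zeta}f\|_D^2 .
\]
The lemma follows from \eqref{hol} and the triangle inequality, with a smaller $c$.
\end{proof}

Fix $\frac12<\theta<1$ and an integer $K\ge3$, and introduce the coordinates
\begin{equation}\label{coord}
y=w/(\theta D),\qquad t=nz .
\end{equation}
A \emph{box} is a cube of side $K$ in these coordinates. Its volume in the original coordinates is $\tau\theta^2K^3/\rho$. We identify it with $[0,K]^3$ and call a particle \emph{inner} if $y\in[1,K-1]^2$. Let $\Q_b$ be the form \eqref{Q} for $M$ particles, with the integration restricted to the box $b$ and no boundary conditions. Let $M'$ be the number of inner particles, a function of the $y_j$.

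\begin{lemma}[Reduction to the disc model]\label{red}
Fix $\theta,K,M$ and $C_0$. Let $W(y,t)$ be measurable with $|W|\le C_0$. Assume that for every $y$ the inequality $\|\nabla\varphi\|^2\ge\int W(y,\cdot)|\varphi|^2$ holds for all $\varphi\in H^1([0,K]^M)$ that vanish on $t_i=t_j$ for all inner neighbors $i,j$. Then
\begin{equation}
n^{-2}\Q_b[\Psi]\ge\int W|\Psi|^2-o(1)\|\Psi\|^2
\end{equation}
as $\rho\to0$, uniformly in $W$, $\Psi$ and the position of $b$.
\end{lemma}

\begin{proof}
We may assume that $\|\Psi\|=1$ and $\Q_b[\Psi]\le C_0n^2$, since otherwise there is nothing to prove. Rescale $\Psi$ unitarily to the coordinates \eqref{coord}. Then $\|\nabla_t\Psi\|^2\le n^{-2}\Q_b[\Psi]\le C_0$.

Fix a pair $i,j$ and let $Y$ be the set of $y$ for which $i$ and $j$ are inner neighbors. We apply Lemma \ref{three} in $\zeta=w_i-w_j$, at fixed midpoint $(w_i+w_j)/2$ and fixed values of the other variables. If the midpoint is inner and $|\zeta|\le D$, both particles are in the box. Moreover $4\partial_{\bar\zeta}+\zeta=\Db_i-\Db_j$.

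Integrate over the slab $|t_i-t_j|\le a$, where $a=r_0n$. In this slab $v\ge v_0$ when $|\zeta|\le r_0$. The mass of $\Psi$ in the slab is at most $Ca$, by the bound of the supremum over $t_i$ by the $H^1$ norm. Hence
\[
\int_{Y}\int_{|t_i-t_j|\le a}|\Psi|^2\le C\rho^{-\theta'}n^2+Ce^{-cm}a=o(a).
\]
For any $\varphi\in H^1([0,K]^M)$,
\[
\int_{t_i=t_j}|\varphi|^2\le\frac2a\int_{|t_i-t_j|\le a}|\varphi|^2+2a\|\partial_i\varphi\|^2 .
\]
Let $\Gamma_y[\varphi]$ be the sum of $\int_{t_i=t_j}|\varphi|^2$ over all pairs of inner neighbors. We have shown that
\begin{equation}\label{trace}
\int\Gamma_y[\Psi(y,\cdot)]\,dy=o(1).
\end{equation}

For every $\epsilon>0$ there is a $\kappa$, independent of $y$ and $W$, such that
\begin{equation}\label{pen}
\|\nabla\varphi\|^2+\kappa\Gamma_y[\varphi]\ge\int W(y,\cdot)|\varphi|^2-\epsilon\|\varphi\|^2\qquad\text{for all }\varphi\in H^1([0,K]^M).
\end{equation}
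Otherwise there are normalized $\varphi_l$ violating \eqref{pen} with $\kappa=l$ and potentials $W_l$. Only finitely many neighbor relations exist, so we may assume it is the same for all $l$. A subsequence of $\varphi_l$ converges weakly in $H^1$ and strongly in $L^2$ to a function $\varphi$ with vanishing traces. Then
\[
\|\nabla\varphi\|^2\ge\int W_l|\varphi|^2=\int W_l|\varphi_l|^2-o(1)\ge\|\nabla\varphi_l\|^2+\epsilon-o(1),
\]
which contradicts weak lower semicontinuity. Integrating \eqref{pen} over $y$ and using \eqref{trace} proves the lemma.
\end{proof}

By Proposition \ref{disc}, applied to the inner particles with the other variables fixed, we may take $W=\mu M'-\tau K^2P_K(\mu)$ as long as $M$ is bounded. For large $M$ we argue as in \cite{LY}. Fix $M_0$, split the particles into at most $1+M/M_0$ groups of size at most $M_0$, and drop the interaction between different groups. This gives, in the sense of forms,
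\begin{equation}\label{box}
n^{-2}\Q_b\ge\mu M'-\Big(1+\frac M{M_0}\Big)\big(\tau K^2P_K(\mu)+o(1)\big),
\end{equation}
uniformly in $M$ and in $\mu$ on bounded sets.

\begin{proposition}[Lower bound for the QM energy]\label{lower}
Let $h\ge0$ be a bounded, Riemann integrable function of compact support. In the limit \eqref{lim}, uniformly in normalized $\Psi$,
\begin{equation}
\frac{\Q[\Psi]}{Nn^2}\ge\int h\,\sigma_\Psi-\frac2{3\pi}\int h^{3/2}-o(1).
\end{equation}
\end{proposition}

\begin{proof}
Tile $\R^3$ by boxes, split the integral \eqref{Q} according to the boxes the particles are in, and drop the interactions between different boxes. Let $\mu_b$ be the supremum of $h(x/L)$ over $b$. We use \eqref{box} with $\mu=\mu_b$ in the $O(N/K^3)$ boxes where $\mu_b>0$, and $\Q_b\ge0$ in the others.

Now average over all translations of the tiling. Each particle is inner with probability $(1-2/K)^2$. The boxes are small compared with $L$ by \eqref{lim}, so sums over boxes are Riemann sums. With \eqref{PK} we obtain
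\[
\frac{\Q[\Psi]}{Nn^2}\ge\Big(1-\frac2K\Big)^2\int h\sigma_\Psi-\frac1{\theta^2}\int\Big(\frac{2}{3\pi}h^{3/2}+\frac hK\Big)-\frac{C_K}{M_0}-o(1).
\]
Let $M_0\to\infty$, then $K\to\infty$ and $\theta\to1$.
\end{proof}

Take $h=[\mu^\TF-V]_+$. Since $h+V\ge\mu^\TF$, Eq.\ \eqref{tf} gives $\liminf E^\QM/(Nn^2)\ge E^\TF$.

For the upper bound we first construct a state in a single cell. Its building blocks are the functions
\begin{equation}
\phi_b(w)=\pi^{-1/2}\exp\big(-\tfrac12|w-b|^2+i\operatorname{Im}(\bar bw)\big),\qquad b\in\mathbb C .
\end{equation}
They satisfy $\Db\phi_b=0$ and $|\langle\phi_b,\phi_{b'}\rangle|=e^{-|b-b'|^2/2}$. Their phase cancels the vector potential at $b$, like that of the trial function for ultrarapid rotation in \cite{BCPY}.

\begin{lemma}[Trial state in a cell]\label{cell}
Fix $1<\theta<2$ and integers $K,J\ge1$. Let $\nu=\lceil\ln m\rceil$ and $M=\nu^2J$. Let $R$ be the rhombus spanned by a $\nu\times\nu$ block of a triangular lattice of spacing $\theta D$, and let $R'$ be its neighborhood of width $4|\ln\rho|^{1/2}+1$. For either statistics there is a normalized function $\Psi$ of $M$ particles, supported in $(R'\times[0,K/n])^M$, such that
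\begin{equation}
n^{-2}\Q[\Psi]\le E_0+o(\nu^2),\qquad E_0=\nu^2\sum_{j=1}^J(\pi j/K)^2 .
\end{equation}
\end{lemma}

\begin{proof}
We work in the variables $(w,t)$, $t=nz$, and use the norm
\[
\|\Psi\|_*^2=\|\Psi\|^2+\|\nabla_t\Psi\|^2+n^{-2}\sum_j\|\Db_j\Psi\|^2 .
\]
Since $M=O(\ln^2m)$, factors such as $C^M$ and $M!$ are $e^{o(m)}$.

\emph{Step 1: Independent columns.} Assign $J$ particles to each site of the block, and let $b(i)$ be the site of particle $i$. Put $\Phi=\prod_i\phi_{b(i)}(w_i)$. Let $\varphi(t)$ be the product over the sites of the normalized Dirichlet ground states of the simplex $0<t_1<\dots<t_J<K$, extended by zero. These are Slater determinants of sines, so $\varphi$ has energy $E_0$. The function $\varphi$ and its gradient are bounded by $C^M$. The marginals of $\varphi^2$ in at most four variables are bounded by $C$.

For a pair $i,j$, the kernel of $\Db_i$ and $\Db_j$ factorizes into center of mass and relative motion. An orthogonal basis for the latter is $\zeta^ke^{-|\zeta|^2/4}$, $k\ge0$, with $\zeta=w_i-w_j$. Let $\Pi_{ij}$ be the projection onto $k<\theta m$. In the state $\Phi$ the index $k$ is Poisson distributed with mean $|b(i)-b(j)|^2/2$. This mean is at least $\theta^2m$ for different sites, so by Chernoff's bound
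\begin{equation}\label{poisson}
\|\Pi_{ij}\Phi\|^2\le e^{-cm}\qquad\text{if }b(i)\ne b(j),
\end{equation}
with $c=\theta(\theta-1-\ln\theta)>0$. Put $s=e^{-cm/4}$.

Next we prevent two pairs from crossing simultaneously. Let $\xi_0(r)$ be $0$ for $r\le3s$, be $1$ for $r\ge\sqrt s$, and be linear in $\ln r$ in between. Let $\xi(t)$ be the product of
\[
\xi_0\Big(\big((t_i-t_j)^2+(t_k-t_l)^2\big)^{1/2}\Big)
\]
over all choices of two different pairs $\{i,j\}\neq\{k,l\}$. The bound on the marginals gives $\|(1-\xi)\varphi\|^2\le CM^8s$ and
\[
\int|\nabla\xi|^2\varphi^2\le CM^8/|\ln s|=o(1).
\]
As $\varphi$ is an eigenfunction, it follows that
\begin{equation}\label{xi}
\|\xi\varphi\|=1-o(1),\qquad\|\nabla(\xi\varphi)\|^2=E_0\|\xi\varphi\|^2+o(1).
\end{equation}
We set $\Psi_1=\xi\varphi\,\Phi$.

\emph{Step 2: Removing small relative angular momenta.} Let $\chi_{ij}(t)$ equal $1$ for $|t_i-t_j|\le s$, equal $0$ for $|t_i-t_j|\ge2s$, and be linear in between. Define
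\[
\Psi_2=\Psi_1-\sum_{i<j}\chi_{ij}\,\xi\varphi\,\Pi_{ij}\Phi .
\]
This function is still annihilated by all $\Db_j$. We estimate the squared norm $\|\cdot\|_*^2$ of each term of the sum. If $b(i)\ne b(j)$, it is at most $e^{o(m)}s^{-2}e^{-cm}$ by \eqref{poisson}. If $b(i)=b(j)$, then $|\varphi|\le C^Ms$ on the support of $\chi_{ij}$, and this support has measure at most $C^Ms$. The squared norm is then at most $e^{o(m)}s$. Thus, for some $c'>0$,
\begin{equation}\label{12}
\|\Psi_2-\Psi_1\|_*\le e^{-c'm}.
\end{equation}

\emph{Step 3: Cutoffs.} Let $\mathcal N$ be the set where some $|x_i-x_j|\le2R_0$, or some $w_i$ has distance at least $\varrho=4|\ln\rho|^{1/2}$ from $R$. We claim that
\begin{equation}\label{N}
\int_{\mathcal N}\big(|\Psi_2|^2+|\nabla_t\Psi_2|^2\big)\le\rho^{1+\theta+o(1)} .
\end{equation}

If $|x_i-x_j|\le2R_0$, then $|t_i-t_j|\le2R_0n<s$. There $\chi_{ij}=1$, and $\xi\chi_{kl}=0$ for every other pair. Hence $\Psi_2=\xi\varphi\,(1-\Pi_{ij})\Phi$ on this set. For $k\ge\theta m$, the normalized function $\zeta^ke^{-|\zeta|^2/4}$ has mass at most
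\[
(2R_0^2)^{k+1}/(k+1)!\le\rho^{\theta+o(1)}
\]
in the disc $|\zeta|\le2R_0$, and different $k$ are orthogonal on this disc. The integration over $t$ gives a further factor $n\rho^{o(1)}$. This part of $\mathcal N$ therefore obeys \eqref{N}.

For the remaining part it suffices to bound the tails of $\Phi$ and $\Pi_{ij}\Phi$. Each $|\phi_b|^2$ has mass $e^{-\varrho^2}$ beyond distance $\varrho$ from $b$. In $\Pi_{ij}\Phi$ the center of mass of the pair has a Gaussian distribution centered in $R$, with mass $e^{-\varrho^2/2}$ beyond distance $\varrho/2$. The relative coordinate has mass at most $2^{\theta m+1}e^{-\varrho^2/4}$ in $|\zeta|\ge\varrho$. These tails contribute at most $\rho^{4+o(1)}$, and \eqref{N} is proved.

Let $G$ be a product of Lipschitz cutoffs such that $0\le G\le1$, $|\nabla G|\le CM^2$ in the original variables, and $G=1$ outside $\mathcal N$. We choose it to vanish if some $|x_i-x_j|\le R_0$ or some $w_i\notin R'$. Put $\Psi_3=G\Psi_2$. Since $\Db_j\Psi_2=0$, Eq.\ \eqref{N} gives
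\[
\|\Psi_3-\Psi_2\|_*^2\le n^{-2}\rho^{1+\theta+o(1)}=\rho^{\theta-1+o(1)} .
\]
With \eqref{12} we get $\|\Psi_3-\Psi_1\|_*\le2e^{-c'm}$. The interaction vanishes on the support of $\Psi_3$.

\emph{Step 4: Statistics.} Let $\mathcal S=\sum_\pi(\pm1)^\pi\pi$ be the sum over all permutations of the particles, with the signs required by the statistics. Consider two different terms of $\mathcal S\Psi_1$. If they assign the particles to the same sites, they have disjoint supports in $t$. Otherwise their transverse factors have overlap at most $e^{-\theta^2D^2/2}\le e^{-m}$. Hence
\begin{align*}
\|\mathcal S\Psi_1\|^2&=M!\,\|\xi\varphi\|^2\big(1+O(M!\,e^{-m})\big),\\
\|\nabla_t\mathcal S\Psi_1\|^2&=M!\,\|\nabla(\xi\varphi)\|^2\big(1+O(M!\,e^{-m})\big).
\end{align*}
Also $\|\mathcal S(\Psi_3-\Psi_1)\|_*\le2M!\,e^{-c'm}\to0$, and $\mathcal S\Psi_3$ has no interaction energy. By \eqref{xi} the normalization of $\mathcal S\Psi_3$ has the required properties.
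\end{proof}

\begin{proposition}[Upper bound on the QM energy]\label{upper}
In the limit \eqref{lim}, $\limsup E^\QM/(Nn^2)\le E^\TF$.
\end{proposition}

\begin{proof}
Fix $\theta$ and $K$ as in Lemma \ref{cell}. We have $|\ln\rho|^{1/2}/(\nu D)=O((\ln m)^{-1/2})\to0$. Space can therefore be tiled by congruent prisms of volume $(1+o(1))\,\theta^2\nu^2K/\rho$, each of which contains a translate of $R'\times[0,K/n]$ at distance at least $R_0$ from its boundary. The prisms are small compared with $L$. For the flat trap we keep only those inside the cube.

In the prism with center $Lx$ we place the state of Lemma \ref{cell} with
\[
J=\lceil\theta^3K\sigma^\TF(x)\rceil,
\]
and leave the prism empty if $J=0$. Only finitely many values of $J$ occur. The total number of particles is at least $(\theta-o(1))N$, and so exceeds $N$ for small $\rho$. Different prisms do not interact and have disjoint supports, so the energy of the symmetrized or antisymmetrized product is the sum of the energies. Using $\sum_{j\le J}j^2\le(J+1)^3/3$ and Riemann sums, it is at most
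\[
Nn^2\big(\theta^7E^\TF+C/K+o(1)\big).
\]
All terms in the Hamiltonian are nonnegative, so the ground state energy is nondecreasing in the number of particles. The same bound thus holds for $E^\QM$. Let $K\to\infty$ and $\theta\to1$.
\end{proof}

Together with the lower bound this proves the first statement of Theorem \ref{thE}. Eq.\ \eqref{main} follows by choosing $L$ sufficiently large for each $\rho$, since $\pi^2n^2/3=4\pi^2m^2\rho^2/B^2$.

\subsection{Convergence of the QM particle density}

\begin{proof}[Proof of Theorem \ref{thD}]
Apply Proposition \ref{lower} with $h=[\mu^\TF-V+\epsilon f]_+$, for which $h+V\ge\mu^\TF+\epsilon f$. For approximate ground states, Theorem \ref{thE} and \eqref{tf} then give
\begin{align*}
\limsup\ \epsilon\int f\sigma_\Psi&\le\frac2{3\pi}\int\Big([\mu^\TF-V+\epsilon f]_+^{3/2}-[\mu^\TF-V]_+^{3/2}\Big)\\
&=\epsilon\int f\sigma^\TF+o(\epsilon).
\end{align*}
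Divide by $|\epsilon|$ and let $\epsilon\to0$ from both sides.
\end{proof}

\subsection{Crystallization}

\begin{proof}[Proof of Theorem \ref{thC}]
We use the coordinates \eqref{coord} with $\frac12<\theta<1$. If $\theta$ is close enough to 1, depending only on $T$ and $\delta$, a particle that is $(2T,\delta/2)$-regular in these coordinates is $(T,\delta)$-regular in the coordinates of the theorem.

Fix $\eta>0$. Let $C_1$ and $K_1$ be given by Proposition \ref{order} for the parameters $2T,\delta/2,\eta$, and let $K\ge K_1$. Let $I_b$ be the number of inner particles in the box $b$ that are irregular within the configuration of inner particles of $b$. For $M\le M_0$, Proposition \ref{order} and Lemma \ref{red} give
\begin{equation}\label{boxI}
n^{-2}\Q_b\ge\pi^2M'-\tau K^2P_K(\pi^2)+\frac{I_b-\eta K^3}{C_1}-\frac{C_KM}{M_0}-o(1).
\end{equation}
For $M>M_0$ the same bound follows from \eqref{box} with $\mu=\pi^2+1$, because $I_b\le M'$ and $C_1\ge1$.

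Sum \eqref{boxI} over the boxes that meet the trap. Their number is $(1+o(1))N/(\tau\theta^2K^3)$. Then average over translations of the tiling. For a particle at distance more than $2T+1$ from the boundary of its box, regularity within the box is the same as regularity in the full configuration. The other particles make up a fraction $O((T+1)/K)$ on average.

Let $q$ be the upper limit of the expected fraction of particles that are not $(T,\delta)$-regular. Using $\Q[\Psi]/(Nn^2)\to\pi^2/3$ and \eqref{PK}, and letting $M_0\to\infty$, we find
\[
q\le\frac{C(T+1)}K+\frac{\eta}{\tau\theta^2}+C_1\Big\{\frac{\pi^2}3-\pi^2\Big(1-\frac2K\Big)^2+\frac1{\theta^2}\Big(\frac{2\pi^2}3+\frac{\pi^2}K\Big)\Big\}.
\]
The constant $C_1$ does not depend on $K$ or $\theta$, and the curly bracket tends to zero as $K\to\infty$ and $\theta\to1$. Hence $q\le\eta/\tau$. Since $\eta$ was arbitrary, $q=0$.
\end{proof}

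\appendix
\section{Nearly band-limited functions that vanish on intervals}

The following lemma was used in the proof of Proposition \ref{order}. It is of Logvinenko--Sereda type, and its proof is a simple case of the method of \cite{Ko}.

\begin{lemma}\label{band}
Let $0<s\le\ell$ and $\epsilon>0$. For $f\in L^2([0,K])$ put $f_>=\one(p^2>2\pi^2)f$. Let $U$ be the set of points within distance $\ell$ of some interval of length $s$ in $[0,K]$ on which $f$ vanishes. Then
\[
\int_U|f|^2\le\epsilon\|f\|^2+C\|f_>\|^2,
\]
with $C$ depending only on $s,\ell$ and $\epsilon$.
\end{lemma}

\begin{proof}
The function $g=f-f_>$ is a cosine sum with frequencies at most $\sqrt2\pi$. Hence $\|g^{(d)}\|\le(\sqrt2\pi)^d\|f\|$ for every $d$.

Cover $[0,K]$ by consecutive intervals of length $\ell$. For each one that meets $U$, let $I$ be its $2\ell$-neighborhood in $[0,K]$. These intervals $I$ cover $U$ with bounded overlap. Each has length at most $5\ell$ and contains an interval $J$ of length $s$ on which $g=-f_>$.

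Let $q$ be the Taylor polynomial of $g$ of degree $d-1$ at an endpoint of $I$. Then
\[
\|g-q\|_{L^2(I)}\le\frac{(5\ell)^d}{(d-1)!}\,\|g^{(d)}\|_{L^2(I)} .
\]
Expanding $q$ in the Legendre polynomials of $J$ gives $\|q\|_{L^2(I)}\le\lambda^d\|q\|_{L^2(J)}$, with $\lambda\ge1$ depending only on $\ell/s$. Therefore
\[
\|g\|_{L^2(I)}\le\lambda^d\|f_>\|_{L^2(I)}+\frac{2(5\ell\lambda)^d}{(d-1)!}\,\|g^{(d)}\|_{L^2(I)} .
\]
Square, sum over $I$, and choose $d$ large.
\end{proof}

\end{document}
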